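\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\numberwithin{equation}{section}

\title[Regularity for fractional perimeters in normed spaces]{An Allard-type regularity theorem for fractional perimeters in normed spaces}
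\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\|\cdot\|$ be an arbitrary norm in $\R^{n+1}$, let $0<\alpha<s<1$, and consider the fractional perimeter with kernel $\|x-y\|^{-n-1-s}$. Suppose that a set $E$ is a critical point for inner variations in a ball, and that it differs there from a half-space through the center by a set of small volume. We prove that $E$ is a $C^{1,\alpha}$ subgraph in the ball of half the radius. We assume no minimality, stability, density bound or quantitative energy bound, and we use no monotonicity formula. The theorem extends to sets with controlled first variation. In the Euclidean case, this answers the regularity question of Millot, Sire, and Wang for surfaces of prescribed nonlocal mean curvature.
\end{abstract}

\maketitle

\section{Introduction}

A guiding principle of geometric measure theory is that a surface which solves a variational problem and lies close to a plane should be smooth. For the area functional this was proved by De Giorgi for minimizers and by Allard \cite{All1} for critical points. Allard's argument rests on the monotonicity formula, which is tied to the Euclidean structure (see \cite{All2}). The present paper deals with the corresponding problem for nonlocal perimeters, where we show that the Euclidean structure can be dispensed with.

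Let $d=n+1\geq2$ and $0<s<1$. Given a norm $\|\cdot\|$ in $\R^d$, put $K(z)=\|z\|^{-d-s}$. The fractional perimeter of a measurable set $E\subset\R^d$ in an open set $W$ is
\[
P(E,W)=\iint_{(E\times E^c)\setminus(W^c\times W^c)}K(x-y)\,dx\,dy .
\]
It was introduced by Caffarelli, Roquejoffre, and Savin \cite{CRS} for the Euclidean norm and by Ludwig \cite{Lu} in general. Suppose that $P(E,W)<\infty$ for all $W\Subset U$. For a vector field $X\in C^1_c(U;\R^d)$ with flow $\Phi_t$, the first variation is
\[
\delta P_E(X)=\frac{d}{dt}\Big|_{t=0}P(\Phi_t(E),W),\qquad \supp X\subset W\Subset U,
\]
and $E$ is called \emph{stationary} in $U$ if $\delta P_E\equiv0$. Throughout, $\partial E$ is the set of points all of whose neighborhoods meet both $E$ and $E^c$ in positive measure.

For minimizers, the following was shown in \cite{CRS}.

\begin{theoremA}
Let the norm be Euclidean and let $E$ minimize $P(\cdot,B(0,1))$. If $\partial E\cap B(0,1)$ lies in a sufficiently thin slab, then $\partial E\cap B(0,1/2)$ is a $C^{1,\gamma}$ graph for some $\gamma>0$.
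\end{theoremA}

There is also a theory for almost minimizers (see \cite{DSVV}), and there are perimeter and flatness estimates for stable sets with general kernels \cite{CSV}. Arbitrary critical points were studied by Millot, Sire, and Wang \cite{MSW}. They considered the prescribed nonlocal mean curvature equation in the weak form
\begin{equation}\label{eqpresc}
\delta P_E(X)=\int_E\dv(gX)\,dx\quad\text{for all }X\in C^1_c(U;\R^d),
\end{equation}
and obtained this result.

\begin{theoremB}
Let the norm be Euclidean and let $U$ be smooth and bounded. Suppose that $P(E,U)<\infty$ and that \eqref{eqpresc} holds with $g\in W^{1,q}(U)$, $q>d/(1+s)$. Then $E\cap U$ is essentially open, and $\partial E\cap U$ is empty or has Minkowski dimension $n$.
\end{theoremB}

In \cite[Remark 1.5]{MSW} they left open whether stationary sets, or solutions of \eqref{eqpresc}, have regularity like that of minimizers. Wang, Wei, and Wu \cite{WWW} took the next step.

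\begin{theoremC}
Let the norm be Euclidean and let $E$ be stationary in $U$. Then $\partial E\cap U$ is $n$-rectifiable and has locally finite $\HH^n$ measure.
\end{theoremC}

Very recently, an improvement of flatness for stationary sets was obtained in the preprint \cite{IF}, again for the Euclidean fractional perimeter.

Theorems B and C depend on the Caffarelli--Silvestre extension and on its monotonicity formula. To our knowledge, neither tool is available for a norm that does not come from a scalar product. The problem we solve is whether flatness implies regularity for critical points in that generality.

In order to include \eqref{eqpresc}, we say that $E$ is \emph{$(\Lambda,\alpha)$-stationary} in $U$ if $P(E,W)<\infty$ for all $W\Subset U$ and
\begin{equation}\label{eqalmost}
|\delta P_E(X)|\leq\Lambda\,r^{d-s+\alpha}\|\nabla X\|_\infty\quad\text{whenever }B(x,r)\subset U,\ X\in C^1_c(B(x,r);\R^d).
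\end{equation}
We write $x=(x',x_d)\in\R^n\times\R$ and $H=\{x_d<0\}$. Our main result reads as follows.

\begin{theorem}\label{teomain}
Let $\|\cdot\|$ be any norm in $\R^{d}$ and let $0<\alpha<s<1$. There are constants $\epsilon_0,C>0$ with the following property. If $E$ is $(\epsilon_0,\alpha)$-stationary in $B(0,1)$ and
\[
|(E\triangle H)\cap B(0,1)|\leq\epsilon_0,
\]
then, up to a null set, $E$ coincides in $B(0,1/2)$ with $\{x_d<\psi(x')\}$ for a function $\psi$ with $\|\psi\|_{C^{1,\alpha}}\leq C$.
\end{theorem}

The norm need not be smooth or strictly convex. This has no local counterpart, since every monotone staircase minimizes the $\ell^1$ perimeter in the plane. A large part of the proof consists of the following density estimate, whose constant is independent of the energy of $E$.

\begin{theorem}\label{teodens}
For any norm and $0<\alpha<s<1$, there is $\epsilon_1>0$ such that if $E$ is $(\epsilon_1,\alpha)$-stationary in $B(0,1)$ and $|E\cap B(0,1)|\leq\epsilon_1$, then $|E\cap B(0,1/2)|=0$.
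\end{theorem}

To state some consequences, consider the solid version of Carleson's coefficient,
\[
\varepsilon_E(x,r)=\frac1{r^d}\inf_{H'}|(E\triangle H')\cap B(x,r)|,
\]
where $H'$ ranges over the half-spaces with $x\in\partial H'$. We call $x\in\partial E$ \emph{regular} if $E$ is a rotated $C^{1,\alpha}$ subgraph near $x$.

\begin{coro}\label{coro1}
Let the norm be arbitrary and let $E$ be $(\Lambda,\alpha)$-stationary in $U$, with $0<\alpha<s$.
\begin{itemize}
\item[(a)] A point $x\in\partial E\cap U$ is regular if and only if $\liminf_{r\to0}\varepsilon_E(x,r)<\epsilon_0$.
\item[(b)] If $E$ has locally finite classical perimeter in $U$, then $\HH^n$-almost every point of $\partial E\cap U$ is regular.
\item[(c)] If $U=\R^d$, $\Lambda=0$, and $\liminf_{r\to\infty}\varepsilon_E(0,r)<\epsilon_0$, then $E$ is a half-space.
\end{itemize}
\end{coro}

\begin{coro}\label{coro2}
In Theorem B suppose, as we may, that $q<d$, and let $\alpha=1+s-d/q$. Then $\partial E\cap U$ is a $C^{1,\alpha}$ hypersurface outside a relatively closed set of Hausdorff dimension at most $n-1$.
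\end{coro}

Let us compare these results with the closest work. We know \cite{IF} only through excerpts, and we claim no priority for the regularity of stationary sets with the Euclidean kernel. Our contribution is the passage to all norms and to the condition \eqref{eqalmost}, with smallness assumed only in volume. Kwa\'snicki and Thompson \cite{KT} proved universal volume estimates for viscosity subsolutions whose boundary has zero Lebesgue measure. Theorem \ref{teodens} assumes neither property. We should also point out what is not proved here: for a non-Euclidean norm and a set of infinite classical perimeter, we do not know whether flat points must exist.

The scheme of the proof comes from the work of Tolsa and Wang \cite{TW} on Carleson's $\varepsilon$-coefficients. They replace the boundary by a graph and identify a geometric average with a Littlewood--Paley piece of that graph, up to an error of higher order in the flatness. They then control affine approximations by these pieces and absorb the error in a weighted sum over scales. We apply this scheme to the first variation. In \cite{TW} the boundary is Ahlfors regular and Reifenberg flat before the scheme starts, and we have neither property. The substitute comes from convex geometry. By a theorem of Berck \cite{Be}, the Fourier symbol of $P$ is the $s$-th power of a norm, and this makes the associated stress tensor uniformly elliptic.

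Several other ideas are borrowed. The invertibility of averaged stress tensors is analogous to the atomic condition of \cite{DDG}. The barrier in Lemma \ref{lemdoub} is modeled on the doubling property of adjoint solutions \cite{FS}. The splitting in Lemma \ref{lemsplit} uses the calibration of half-spaces from \cite{Ca,Pa}. The test field in Lemma \ref{lemexc} is the usual one for anisotropic tilt estimates \cite{All3}, and the treatment of large scales in the iteration follows \cite{CRS}.

The paper is organized in the following way. Section \ref{secprelim} introduces the stress tensor, and Section \ref{seclinear} contains the Littlewood--Paley estimate. Theorem \ref{teodens} is proved in Section \ref{secdens}. In Section \ref{secflat} we reduce the remaining results to a Main Lemma, which is proved in Sections \ref{secgraph} and \ref{secfinal}.

\section{Preliminaries}\label{secprelim}

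Fix $\lambda\geq1$ such that $\lambda^{-1}|z|\leq\|z\|\leq\lambda|z|$. All constants, including those implicit in $\lesssim$ and $\approx$, depend only on $n,s,\alpha,\lambda$. In particular, we are free to rotate the coordinates. Balls are Euclidean, $B_r=B(0,r)$, and $B_r'$ is the corresponding ball in $\R^n$. For matrices we write $A:B=\sum A_{ij}B_{ij}$, $(a\otimes e)_{ij}=a_ie_j$, and $(\nabla X)_{ij}=\partial_jX_i$. The divergence of a matrix field is taken row by row.

\subsection{The first variation}
The kernel $K$ is even, $K(z)\approx|z|^{-d-s}$, and $|z||\nabla K(z)|\lesssim K(z)$ a.e. A change of variables and dominated convergence give
\[
\delta P_E(X)=\int_E\int_{E^c}k_X(x,y)\,dy\,dx,
\]
where
\[
k_X(x,y)=\big(\dv X(x)+\dv X(y)\big)K(x-y)+\nabla K(x-y)\cdot\big(X(x)-X(y)\big).
\]
The function $k_X$ is symmetric, vanishes unless $x$ or $y$ is in $\supp X$, and satisfies $|k_X|\lesssim\|\nabla X\|_\infty K(x-y)$. By mollification, \eqref{eqalmost} extends to Lipschitz fields with compact support. If $E$ is $(\Lambda,\alpha)$-stationary, then so is $E^c$, and $(E-x)/r$ is $(\Lambda r^\alpha,\alpha)$-stationary. The energy measure of $E$ is
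\[
d\mu=\one_E\,V\,dx,\qquad V(x)=\int_{E^c}K(x-y)\,dy .
\]
In double integrals we often omit the argument $x-y$ of a kernel.

\subsection{Convexity and the stress tensor}
We need the following case of the theorem on the convexity of $L_p$-intersection bodies.

\begin{theorem}[Berck \cite{Be}]\label{teoberck}
If $L\subset\R^d$ is an origin-symmetric convex body and $0<s<1$, then $\xi\mapsto\big(\int_L|\xi\cdot x|^s\,dx\big)^{1/s}$ is a norm.
\end{theorem}

In polar coordinates,
\[
m(\xi):=\int\big(1-\cos(2\pi\xi\cdot z)\big)K(z)\,dz=c_{d,s}\int_{\|x\|\leq1}|\xi\cdot x|^s\,dx .
\]
Hence $m=F^s$ for a norm $F\approx|\cdot|$. Consider the compact convex set of matrices
\[
\cC=\{\Id-sM:\ F(M\xi)\leq F(\xi)\text{ for all }\xi\in\R^d\}.
\]
Let $\cK(z)=2K(z)\,\Id+\nabla K(z)\otimes z$. For $v\in H^{s/2}(\R^d)$, the energy and the stress of $v$ are
\[
\cQ(v)=\frac12\iint|v(x)-v(y)|^2K,\qquad \cT(v)=\frac12\iint|v(x)-v(y)|^2\cK .
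\]

\begin{lemma}\label{lemstress}
We have $\cT(v)\in\cQ(v)\,\cC$, and $|T|+|T^{-1}|\lesssim1$ for $T\in\cC$. Further, for every unit vector $e$ there is $a\in\R^d$ such that
\begin{equation}\label{eqa}
a\cdot e=1,\qquad|a|\lesssim1,\qquad T:(a\otimes e)\geq1-s\quad\text{for all }T\in\cC .
\end{equation}
\end{lemma}

\begin{proof}
For a matrix $A$ and $L_t=\Id+tA$ with $t$ small,
\[
\int\big(1-\cos(2\pi\xi\cdot z)\big)(\det L_t)^2K(L_tz)\,dz=(\det L_t)\,m(L_t^{-\top}\xi).
\]
Differentiating at $t=0$ we find that, for a.e.\ $\xi$,
\[
\int\big(1-\cos(2\pi\xi\cdot z)\big)\cK(z)\,dz=m(\xi)\Big(\Id-s\,\frac{\xi\otimes\nabla F(\xi)}{F(\xi)}\Big).
\]
Since $F$ is a norm, $|\nabla F(\xi)\cdot e|\leq F(e)$ for all $e$. So the matrix in parentheses belongs to $\cC$, and the first claim follows from Plancherel's theorem. The second follows from $(1-s)F(\xi)\leq F(T\xi)\leq2F(\xi)$.

By the Hahn--Banach theorem there is $a$ with $a\cdot e=1$ and $|a\cdot\xi|\leq F(\xi)/F(e)$ for all $\xi$. Then $(\Id-sM):(a\otimes e)=1-s\,a\cdot Me\geq1-s$.
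\end{proof}

\subsection{Half-spaces}
Let $H_i=\{y:(y-x)\cdot\nu_i<c_i\}$ with $|\nu_i|=1$, $i=1,2$. It is elementary that
\begin{equation}\label{eqhalf}
r^{-d}\,|(H_1\triangle H_2)\cap B(x,r)|\lesssim|\nu_1-\nu_2|+\frac{|c_1-c_2|}r\quad\text{for all }r>0,
\end{equation}
and that the two sides are comparable if $|c_1|,|c_2|\leq r/2$.

\section{A Littlewood--Paley estimate for the linearized equation}\label{seclinear}

In this section we work in $\R^n$. The linearization of $\delta P$ at $H$ will involve the following operator of order $1+s$:
\[
\cL\phi(x)=\mathrm{p.v.}\int_{\R^n}\big(\phi(x)-\phi(y)\big)K(x-y,0)\,dy .
\]
Let $p_t$ be the kernel of $e^{-t\cL}$. The functions $t\,\cL p_t*f$ will be our Littlewood--Paley pieces of $f$, at the scale $\rho=t^{1/(1+s)}$.

\begin{lemma}\label{lemkernel}
For $j\geq0$ we have $|\nabla^jp_t(x)|\lesssim_j\rho^{-j}\,t\,(\rho+|x|)^{-n-1-s}$.
\end{lemma}

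\begin{proof}
By scaling we take $t=1$. Since $K(z,0)\approx|z|^{-n-1-s}$, we can write $p_1=q*\pi_1$ and $p_1*\pi_2=\wt q$. Here $q,\wt q$ are rotation invariant $(1+s)$-stable densities and $\pi_1,\pi_2$ are probability measures with $\widehat{\pi_i}(\xi)\geq e^{-C|\xi|^{1+s}}$.

It is classical that $|\nabla^jq|\lesssim_jq\approx\wt q\approx(1+|x|)^{-n-1-s}$. See \cite{BG} for the size; the bounds for the derivatives follow because $q'(r)/r$ is a multiple of the density in dimension $n+2$. Thus $|\nabla^jp_1|\lesssim_jp_1$, and in particular $\log p_1$ is Lipschitz. As $\pi_2(B'_R)\geq1/2$ for some $R\lesssim1$, we get $p_1\lesssim p_1*\pi_2=\wt q$.
\end{proof}

\begin{lemma}\label{lemLP}
Let $\|f\|_{L^1(\R^n)}\leq h$, and suppose that
\[
\Big|\int f\,\cL\phi\Big|\leq\theta\,\|\nabla\phi\|_\infty+h\,\|\phi\|_1\quad\text{for all }\phi\in C_c^\infty(B'_3).
\]
Then for every $0<\tau\leq1/4$ there is an affine function $l$ with $\int_{B'_\tau}|f-l|\lesssim\theta+h\,\tau^{d+s}$.
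\end{lemma}

\begin{proof}
By duality, it suffices to bound $\int fb$ when $|b|\leq\one_{B'_\tau}$ and $b$ is orthogonal to the affine functions. For $0<\epsilon<1$, let $\Psi=\int_\epsilon^1p_t*b\,dt$. This function is smooth, and
\[
\cL\Psi=p_\epsilon*b-p_1*b,\qquad\|\Psi\|_\infty+\|\nabla\Psi\|_\infty\lesssim\int_0^1\frac{dt}\rho\lesssim1 .
\]
Lemma \ref{lemkernel} and the vanishing moments of $b$ give $\|p_1*b\|_\infty\lesssim\tau^{n+2}$. Since $t\leq\rho\leq1$, they also give
\begin{equation}\label{eqPsi}
\|\Psi\|_1+\sup_{|x|\geq1/2}\big(|\Psi|+|\nabla\Psi|\big)\lesssim\tau^n\int_0^1\min\Big(1,\frac{\tau^2}{\rho^2}\Big)\,dt\lesssim\tau^{d+s}.
\end{equation}
Let $\zeta$ be smooth with $\one_{B'_1}\leq\zeta\leq\one_{B'_2}$. Then
\[
\cL(\zeta\Psi)(x)-\zeta(x)\cL\Psi(x)=\mathrm{p.v.}\int\big(\zeta(x)-\zeta(y)\big)\Psi(y)K(x-y,0)\,dy .
\]
The region $|x-y|>1/4$ contributes at most $C\|\Psi\|_1$. The region $|x-y|\leq1/4$ contributes only if $|x|\geq3/4$. In that case we write $\Psi(y)=\Psi(x)+O(\tau^{d+s}|x-y|)$ and use the evenness of $K$. By \eqref{eqPsi}, the whole integral is $O(\tau^{d+s})$ uniformly in $x$.

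Applying the hypothesis to $\phi=\zeta\Psi$, we obtain $|\int f\zeta\,(p_\epsilon*b)|\lesssim\theta+h\,\tau^{d+s}$. Now let $\epsilon\to0$.
\end{proof}

\section{The density estimate}\label{secdens}

\subsection{Matrix fields supported on a small set}
The next lemma is a quantitative relative of Allard's strong constancy lemma \cite{All3} and of the theorem of De Philippis and Rindler \cite{DR}. See \cite{GR} for related concentration questions. The proof is a heat flow argument of the kind used in \cite{BCT}. We include it for completeness and claim no novelty for the statement.

\begin{lemma}\label{lemheat}
Let $0\leq\sigma\in L^1(\R^d)$ vanish outside a set $O$ of finite measure, and let $S$ be a measurable matrix field with $S(p)\in\sigma(p)\,\cC$ a.e. Suppose that
\[
\Big|\int S:\nabla X\Big|\leq\theta_1\|\nabla X\|_\infty+\theta_0\|X\|_\infty\quad\text{for all }X\in C^1_c(\R^d;\R^d).
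\]
Then $\int\sigma\lesssim\theta_1+|O|^{1/d}\,\theta_0$.
\end{lemma}

\begin{proof}
Replacing $S$ by $r^dS(r\,\cdot)$ changes $\theta_0$ into $r\theta_0$ and $|O|$ into $r^{-d}|O|$. So it is enough to show that $\int\sigma\lesssim\theta_1+\theta_0$ when $|O|$ is a suitable small constant.

By the Hahn--Banach and Riesz theorems, $\dv(S+R)=\beta$ for a matrix measure $R$ and a vector measure $\beta$ such that $\varrho:=|R|+|\beta|$ has mass $\|\varrho\|\lesssim\theta_1+\theta_0$. Let $\nu=\sigma+\varrho$ and normalize $\|\nu\|=1$. We will show that $\|\varrho\|\gtrsim1$.

A subscript $t$ denotes convolution with the heat kernel $\Gamma_t$. Put
\[
Z=\frac{S_t+R_t}{\nu_t},\qquad q=\frac{\varrho_t}{\nu_t}\in[0,1],\qquad u=\log\nu_t .
\]
By convexity $S_t\in\sigma_t\,\cC$, and so $|Z|\lesssim1$ and $\dist(Z,\cC)\lesssim q$. Hence there is a constant $q_0>0$ such that $|Z^{-1}|\lesssim1$ where $q\leq2q_0$. The equation $\dv(\nu_tZ)=\beta_t$ reads $Z\nabla u=\beta_t/\nu_t-\dv Z$. Therefore
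\begin{equation}\label{eqgradu}
|\nabla u|\lesssim1+|\nabla Z|\quad\text{where }q\leq2q_0 .
\end{equation}

Let $\mathcal D=\Delta+2\nabla u\cdot\nabla-\partial_t$, so that $(\Delta-\partial_t)(\nu_tG)=\nu_t\,\mathcal DG$. Then $\mathcal DZ=0$, $\mathcal Dq=0$, and $\mathcal Du=|\nabla u|^2$. If $G$ is a function of $(Z,q,u)$ which is bounded together with its first two derivatives, then
\begin{equation}\label{eqflow}
-\frac d{dt}\int\nu_tG\,dx=\int\nu_t\,\mathcal DG\,dx .
\end{equation}
The integration by parts is legitimate, since all the terms involved are dominated by the integrable function $(|\partial_t\Gamma_t|+|\nabla\Gamma_t|+|\nabla\Gamma_t|^2/\Gamma_t)*\nu$. The choices $G=|Z|^2$ and $G=q^2$ give
\begin{equation}\label{eqsquare}
\int_0^1\!\!\int\nu_t|\nabla Z|^2\,dx\,dt\lesssim1,\qquad\int_0^1\!\!\int\nu_t|\nabla q|^2\,dx\,dt\leq\|\varrho\| .
\end{equation}

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $N\geq1$, take $G=(1-\chi(q/q_0))\,\chi(u/N)$. Then $G=0$ at $t=1$, because $\nu_1\leq1$, and
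\[
|\mathcal DG|\lesssim|\nabla q|^2+N^{-1}\one_{\{q\leq2q_0\}}|\nabla u|^2 .
\]
By \eqref{eqgradu}, \eqref{eqflow}, and \eqref{eqsquare}, we get $\int\nu_tG\lesssim\|\varrho\|+N^{-1}$ for $0<t<1$. On the other hand,
\[
\int\nu_t(1-G)\leq\int_{\{q>q_0\}}\nu_t+\int\min(\nu_t,e^{2N})\leq C\|\varrho\|+\int\min(\sigma_t,e^{2N}).
\]
We add the two bounds and let $t\to0$. This yields $1\leq C\|\varrho\|+CN^{-1}+e^{2N}|O|$. It remains to take $N$ large and then $|O|$ small.
\end{proof}

\subsection{Localizing the stress}
In this subsection $E$ is $(\Lambda,\alpha)$-stationary in a neighborhood of $\overline{B_1}$. Fix $\varphi\in C^\infty_c(B_1)$ with $\int\varphi^2=1$, and a smooth $\zeta$ with $\one_{B_{3/4}}\leq\zeta\leq\one_{B_{7/8}}$. Let $\ell:\R^d\to[0,1]$ be $\kappa$-Lipschitz, with $0\leq\kappa\leq1/2$, and assume that
\[
I_\ell:=\int_{E\cap B_1}\ell^{-s}\,dx<\infty .
\]
For $p\in\R^d$ we define the window
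\[
\eta_p(x)=\zeta(x)\,\ell(x)^{-d/2}\,\varphi\Big(\frac{p-x}{\ell(x)}\Big),
\]
with $\eta_p(x)=0$ if $\ell(x)=0$. We set
\[
\sigma(p)=\cQ(\eta_p\one_E),\qquad S(p)=\cT(\eta_p\one_E),\qquad X^\sharp(x)=\int X(x+\ell(x)z)\,\varphi(z)^2\,dz .
\]

\begin{lemma}\label{lemloc}
We have $S(p)\in\sigma(p)\,\cC$ for a.e.\ $p$. The function $\sigma(p)-\int\eta_p^2\,d\mu$ is nonnegative, and its integral is at most $CI_\ell$. Moreover, for $X\in C^1_c(\R^d;\R^d)$,
\begin{equation}\label{eqloc}
\Big|\int S:\nabla X\Big|\lesssim\big(\Lambda+I_\ell+\kappa\,\mu(B_1)\big)\|\nabla X\|_\infty+\big(\Lambda+I_\ell+\mu(B_1)\big)\sup_{|x|\geq3/4}|X^\sharp(x)| .
\end{equation}
\end{lemma}

\begin{proof}
If $\ell(x)>0$, then $\int\eta_p(x)^2\,dp=\zeta(x)^2$ and
\begin{equation}\label{eqwindow}
\Big(\int|\eta_p(x)-\eta_p(y)|^2\,dp\Big)^{1/2}\lesssim\min\Big(1,\frac{|x-y|}{\ell(x)}\Big)=:\vartheta(x,y),
\end{equation}
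because $\ell\approx\ell(x)$ in $B(x,\ell(x))$. Observe that $\int\vartheta(x,y)K(x-y)\,dy\lesssim\ell(x)^{-s}$. Now
\[
\sigma(p)=\int_E\int_{E^c}\eta_p(x)^2K+\frac12\int_E\int_E|\eta_p(x)-\eta_p(y)|^2K .
\]
In the last term one of the two points lies in $B_1$, so its integral in $p$ is at most $CI_\ell$. Together with Lemma \ref{lemstress}, this proves the first two claims.

Let $A=\zeta^2(\nabla X)^\sharp$. Where $\ell(x)>0$ we have $A(x)=\int\eta_p(x)^2\,\nabla X(p)\,dp$. The same splitting with $\cK$ in place of $K$ therefore gives
\begin{equation}\label{eqSA}
\int S:\nabla X=\int_{E\cap B_1}\int_{E^c}\cK(x-y):A(x)\,dy\,dx+O\big(I_\ell\|\nabla X\|_\infty\big).
\end{equation}
Also $|A(x)-A(y)|\lesssim\vartheta(x,y)\|\nabla X\|_\infty$. This follows from \eqref{eqwindow} if $|x-y|<\ell(x)$, and it is trivial otherwise.

We compare \eqref{eqSA} with $\delta P_E(Y)$ for the Lipschitz field $Y=\zeta^2X^\sharp$. Almost everywhere,
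\[
|\nabla Y-A|\lesssim\kappa\|\nabla X\|_\infty+\sup_{|x|\geq3/4}|X^\sharp(x)|=:\theta .
\]
Hence $|k_Y(x,y)-\cK(x-y):A(x)|\lesssim\big(\theta+\vartheta(x,y)\|\nabla X\|_\infty\big)K(x-y)$ a.e. The integral of this difference over $(E\cap B_1)\times E^c$ is at most $C\theta\mu(B_1)+CI_\ell\|\nabla X\|_\infty$.

For $x\notin B_1$ we have $k_Y(x,y)=\dv_y\big(Y(y)K(x-y)\big)$, whose integral over $y\in\R^d$ is zero. Thus
\[
\Big|\int_{E\setminus B_1}\int_{E^c}k_Y\Big|=\Big|\int_{E\setminus B_1}\int_{E}k_Y\Big|\lesssim|E\cap B_1|\,\|\nabla Y\|_\infty\leq I_\ell\|\nabla Y\|_\infty .
\]
Finally, $|\delta P_E(Y)|\leq\Lambda\|\nabla Y\|_\infty$ and $\|\nabla Y\|_\infty\lesssim\|\nabla X\|_\infty+\theta$. These estimates prove \eqref{eqloc}.
\end{proof}

We use the lemma twice, first with a constant scale and then with a Whitney scale.

\begin{lemma}\label{lemdoub}
We have $\mu(B_{1/2})\lesssim\mu(B_{1/8})+|E\cap B_1|+\Lambda$.
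\end{lemma}

\begin{proof}
By \eqref{eqa} and a partition of unity on the unit sphere, there is a smooth map $e\mapsto a(e)$, with $C^1$ norm at most $C$, such that $T:(a(e)\otimes e)\geq(1-s)/2$ for all $T\in\cC$. Let $X$ be a $C^1$ field which equals $-(2/3-|p|)_+^N\,a(p/|p|)$ for $|p|\geq1/10$. If the constant $N$ is large enough, then
\[
T:\nabla X(p)\geq(2/3-|p|)_+^{N-1}\quad\text{for }|p|\geq1/10,\ T\in\cC .
\]
Apply Lemma \ref{lemloc} with $\ell\equiv1/100$ and $\kappa=0$. Then $I_\ell\approx|E\cap B_1|$ and $X^\sharp=0$ outside $B_{3/4}$. Consequently,
\[
\mu(B_{1/2})\leq\int_{B_{3/5}}\sigma\lesssim\int_{B_{1/10}}\sigma+\Big|\int S:\nabla X\Big|\lesssim\mu(B_{1/8})+I_\ell+\Lambda .\qedhere
\]
\end{proof}

\begin{lemma}\label{lemdecay}
We have $\mu(B_{1/2})\lesssim|E\cap B_1|^{s/(4d)}\,\mu(B_1)+\Lambda$.
\end{lemma}

\begin{proof}
We may assume that $v=|E\cap B_1|$ is positive and small. Put $\delta=v^{1/2}$ and $\kappa=v^{1/(4d)}$. Let $O$ be the open set where the uncentered maximal function of $\one_{E\cap B_1}$ exceeds $\delta$. It contains almost all of $E\cap B_1$, and $|O|\lesssim v^{1/2}$. We take $\ell=\kappa\dist(\cdot,O^c)$. Then $\sigma$ vanishes outside $O$.

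Let $x\in B_1\cap O$ and $r=\dist(x,O^c)$. The ball $B(x,2r)$ meets $O^c$, and so
\[
|E\cap B_1\cap B(x,2r)|\leq\delta\,|B(x,2r)| .
\]
For $\rho=8\delta^{1/d}r$, it follows that at least half of $B_1\cap B(x,\rho)$ lies in $E^c$. Hence $V(x)\gtrsim\rho^{-s}$, that is, $\ell(x)^{-s}\lesssim\kappa^{-s}\delta^{s/d}\,V(x)$. Integrating, $I_\ell\lesssim v^{s/(4d)}\mu(B_1)$. By Lemmas \ref{lemloc} and \ref{lemheat},
\[
\mu(B_{1/2})\leq\int\sigma\lesssim\Lambda+I_\ell+\big(\kappa+|O|^{1/d}\big)\mu(B_1)\lesssim\Lambda+v^{s/(4d)}\mu(B_1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{teodens}}
Write $\epsilon=\epsilon_1$, $\Theta(x,r)=r^{s-d}\mu(B(x,r))$, and $v(x,r)=r^{-d}|E\cap B(x,r)|$. For $x\in B_{3/5}$ and $r\leq1/4$, the last two lemmas give
\begin{align}
\Theta(x,r/2)&\lesssim\Theta(x,r/8)+v(x,r)+\epsilon,\label{eqD}\\
\Theta(x,r/2)&\lesssim v(x,r)^{s/(4d)}\,\Theta(x,r)+\epsilon.\label{eqG}
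\end{align}
From the definition of $\mu$ we also have
\begin{equation}\label{eqP}
v(x,r)\lesssim\Theta(x,r)\quad\text{if }v(x,r)\leq|B_1|/2 .
\end{equation}

Fix $y\in B_{1/2}$. We first show that the energy near $y$ is small. By the maximal theorem and Lebesgue's differentiation theorem, if $\epsilon$ is small there is $x\in B(y,1/32)$ such that $v(x,r)\leq\epsilon^{1/2}$ for all $r\leq1/4$ and $\Theta(x,r)\to0$ as $r\to0$. Using \eqref{eqG} at the radius $r/2$ and then \eqref{eqD}, we get
\[
\Theta(x,r/4)\leq\tfrac12\,\Theta(x,r/8)+C\epsilon^{1/2}\quad\text{for }r\leq1/4 .
\]
Iterating gives $\Theta(x,1/16)\lesssim\epsilon^{1/2}$, and so $\Theta(y,1/32)\lesssim\epsilon^{1/2}$.

Next we claim that, for suitable constants $C_1,C_2$,
\[
\Theta(y,2^{-k})\leq C_1\epsilon^{1/2}\quad\text{and}\quad v(y,2^{-k})\leq C_2\epsilon^{1/2}\quad\text{for all }k\geq5 .
\]
This holds for $k=5$. If it holds for $k$ and $\epsilon$ is small, then \eqref{eqG} gives the first bound for $k+1$. Since $v(y,2^{-k-1})\leq2^dC_2\epsilon^{1/2}\leq|B_1|/2$, the second follows from \eqref{eqP}, provided that $C_2/C_1$ is large.

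Thus no point of $B_{1/2}$ is a density point of $E$, and $|E\cap B_{1/2}|=0$.\qed

\section{Sets close to a half-space}\label{secflat}

The remaining results will be deduced from the next statement.

\begin{lemma}[\bf Main Lemma]\label{mainlemma}
Let $\gamma=(1-s)/d$. There is $h_0>0$ with the following property. Suppose that $E$ is $(\Lambda,\alpha)$-stationary in $B_{40}$, that $\Lambda\leq h\leq h_0$, and that
\[
\int_{E\triangle H}(1+|x|)^{-d-s}\,dx\leq h .
\]
Then for every $0<\tau\leq1/4$ there is a half-space $H'$ such that
\[
|(E\triangle H')\cap B_\tau|\lesssim h\,\tau^{d+s}+h^{1+\gamma}+\Lambda .
\]
\end{lemma}

\subsection{Absorbing the error: proof of Theorem \ref{teomain}}
We will choose, in this order, a large integer $N$ and small constants $\delta$, $r_0$, $\epsilon_0$. Theorem \ref{teodens}, applied to $E$ and $E^c$ in balls of radius $C\epsilon_0^{1/d}$, shows that
\begin{equation}\label{eqslab0}
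\one_E=\one_H\quad\text{a.e.\ in }B_{3/4}\cap\{|x_d|>C\epsilon_0^{1/d}\}.
\end{equation}
Fix $x\in\partial E\cap B_{3/4}$ and put $r_k=2^{-k}r_0$. We claim that there are half-spaces $H_k=\{y:(y-x)\cdot\nu_k<c_k\}$, with $H_k=H$ for $k\leq N$, such that
\begin{equation}\label{eqind}
|(E\triangle H_k)\cap B(x,r_k)|\leq\delta\,2^{-k\alpha}r_k^d\quad\text{for all }k\in\Z .
\end{equation}
Take $r_0\leq10^{-3}$ with $\delta(4r_0)^{-\alpha}\geq|B_1|$. Then \eqref{eqind} is trivial when $r_k>1/4$. It holds for the other $k\leq N$ if $\epsilon_0$ is small.

Let $k\geq1$ and assume that \eqref{eqind} holds for all indices $j\leq k$. We will construct $H_{k+N}$, and this will prove the claim. For $0\leq j\leq k$, the ball $B(x,\min(|c_j|,r_j))$ lies on one side of $\partial H_j$. By Theorem \ref{teodens}, both $E$ and $E^c$ fill a fixed proportion of it. Hence
\begin{equation}\label{eqcj}
|c_j|\lesssim\delta^{1/d}r_j,
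\end{equation}
and this also holds for $j<0$, since then $c_j=c_0$. The converse of \eqref{eqhalf} now gives
\begin{equation}\label{eqtilt}
|\nu_j-\nu_{j-1}|+\frac{|c_j-c_{j-1}|}{r_j}\lesssim\delta\,2^{-j\alpha}\quad\text{for }j\leq k .
\end{equation}
Summing and using \eqref{eqhalf}, we get $|(E\triangle H_k)\cap B(x,r_j)|\lesssim\delta\,2^{-j\alpha}r_j^d$ for $j\leq k$. Let $\bar x$ be the projection of $x$ onto $\partial H_k$. As $\alpha<s$,
\[
r_k^s\int_{E\triangle H_k}(r_k+|y-\bar x|)^{-d-s}\,dy\leq C\sum_{j\leq k}2^{-(k-j)s}\,\delta\,2^{-j\alpha}\leq C'\delta\,2^{-k\alpha}=:h .
\]

We apply the Main Lemma, after a rotation, to $(E-\bar x)/r_k$, with $\Lambda=\epsilon_02^{-k\alpha}$ and $\tau=2^{1-N}$. By \eqref{eqcj}, $B(x,r_{k+N})\subset B(\bar x,\tau r_k)$ if $\delta$ is small in terms of $N$. We obtain a half-space $H_{k+N}$ with
\[
\frac{|(E\triangle H_{k+N})\cap B(x,r_{k+N})|}{r_{k+N}^d}\leq C\Big(2^{-Ns}+2^{Nd}\delta^\gamma+2^{Nd}\,\frac{\epsilon_0}\delta\Big)\,\delta\,2^{-k\alpha}.
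\]
With our order of choices, the right-hand side can be made at most $\delta\,2^{-(k+N)\alpha}$. This proves \eqref{eqind}.

By \eqref{eqcj} and \eqref{eqtilt}, the half-spaces $H_k$ converge to some $H_x=\{y:(y-x)\cdot\nu(x)<0\}$, with $|\nu(x)-e_d|\lesssim\delta$ and
\[
|(E\triangle H_x)\cap B(x,r)|\lesssim\delta\,(r/r_0)^\alpha\,r^d\quad\text{for all }r>0 .
\]
Given distinct $x,y\in\partial E\cap B_{3/4}$, we compare $H_x$ and $H_y$ in $B(x,2|x-y|)$ and get
\begin{equation}\label{eqholder}
|\nu(x)-\nu(y)|+\frac{|(x-y)\cdot\nu(y)|}{|x-y|}\lesssim\delta\Big(\frac{|x-y|}{r_0}\Big)^\alpha .
\end{equation}
In particular, $|x_d-y_d|\lesssim\delta|x-y|$ if $|x-y|\leq r_0$. Together with \eqref{eqslab0}, this shows that the vertical line over each $x'\in B'_{2/3}$ meets $\partial E\cap B_{3/4}$ in exactly one point $(x',\psi(x'))$.

By \eqref{eqholder}, $\psi$ is differentiable, its graph has normal $\nu$, and $\|\psi\|_{C^{1,\alpha}}\leq C$. The function $\one_E$ is a.e.\ constant on each side of the graph, and \eqref{eqslab0} determines the two constants.\qed

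\subsection{Proof of the corollaries}
Part (a) of Corollary \ref{coro1} follows from Theorem \ref{teomain} by scaling.

By Theorem \ref{teodens}, $\partial E$ coincides in $U$ with the essential boundary of $E$. If $E$ has locally finite perimeter, then by the theorems of Federer and De Giorgi (see \cite{Ma}) we have $\varepsilon_E(x,r)\to0$ at $\HH^n$-almost every point of the essential boundary. This gives (b).

In (c), along a sequence $R\to\infty$ the outer normal of $E$ has $\alpha$-H\"older seminorm at most $CR^{-\alpha}$ on $\partial E\cap B_{R/2}$. So it is constant, and $E$ is a half-space.

For Corollary \ref{coro2}, note that $0<\alpha<s$. If $X\in C^1_c(B(x,r);\R^d)$, the inequalities of H\"older and Sobolev give
\[
\Big|\int_E\dv(gX)\Big|\leq C(g,U)\,r^{d+1-d/q}\|\nabla X\|_\infty .
\]
So $E$ is $(\Lambda,\alpha)$-stationary for some $\Lambda$. For solutions of \eqref{eqpresc} with the Euclidean norm, the monotonicity and compactness results of \cite[Section 6]{MSW} allow the usual Federer--Almgren dimension reduction. It gives the following: outside a set of Hausdorff dimension at most $n-1$, every point of $\partial E\cap U$ has a blow-up in $L^1_{\rm loc}$ which is a cone invariant under the translations along a hyperplane.

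By Theorem \ref{teodens}, this cone is neither empty nor the whole space. So it is a half-space, and Corollary \ref{coro1}(a) applies.\qed

\section{The approximating graph}\label{secgraph}

In the rest of the paper the hypotheses of the Main Lemma are in force. Let $\omega=Ch^{1/d}$ with $C$ large, and assume that $\omega\leq1/4$. Theorem \ref{teodens}, applied to $E$ and $E^c$ in balls of radius $\omega$, gives
\begin{equation}\label{eqslab}
\one_E=\one_H\quad\text{a.e.\ in }B_{20}\cap\{|x_d|>\omega\}.
\end{equation}
We modify $E$ on a null set so that this holds everywhere. In particular $\mu(B(5e_d,4))=0$, and Lemma \ref{lemdoub} in the ball $B(5e_d,32)$ yields
\begin{equation}\label{eqenergy}
\mu(B_{10})\lesssim1 .
\end{equation}

We remove the far part of $E$ and define its mean height $f$:
\[
\wt E=(E\cap B_{10})\cup(H\setminus B_{10}),\qquad w=\one_{\wt E}-\one_H,\qquad f(x')=\int_\R w(x',t)\,dt .
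\]
Then $\|f\|_1\leq\|w\|_1\lesssim h$. The errors will be measured by means of the \emph{inverted pairs}
\[
\cI=\{(x,y)\in\wt E\times\wt E^c:\ x_d>y_d\}
\]
and the excess
\[
\cE(R)=\iint_{\cI\cap\{\min(|x'|,|y'|)<R\}}K(x-y)\,dx\,dy,\qquad 0<R\leq5 .
\]
If $(x,y)\in\cI$, then $|x_d|,|y_d|\leq\omega$ and $|w(x)|+|w(y)|\geq1$. By \eqref{eqenergy}, $\cE(5)\lesssim1$. Since $\int_{|z_d|\leq2\omega}|z|K(z)\,dz\lesssim\omega^{1-s}$, we also have
\begin{equation}\label{eqbasic}
\iint_\cI|x-y|\,K\leq2\iint_{|x_d-y_d|\leq2\omega}|w(x)|\,|x-y|\,K\lesssim h\,\omega^{1-s}.
\end{equation}

\begin{lemma}\label{lemgraph}
We have $\big|\big(\wt E\triangle\{x_d<f(x')\}\big)\cap(B'_1\times\R)\big|\lesssim\cE(1)$.
\end{lemma}

\begin{proof}
Fix $x'$, write $f=f(x')$, and let $Y=\{t:(x',t)\in\wt E\}$. By the definition of $f$, the sets $Y^+=Y\cap(f,\infty)$ and $Y^-=(-\infty,f)\setminus Y$ have the same measure $D=D(x')\leq1$. We claim that
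\begin{equation}\label{eq1d}
D\leq D^{1-s}\lesssim\iint_{t\in Y,\ t'\notin Y,\ t>t'}\frac{dt\,dt'}{(t-t')^{1+s}} .
\end{equation}
If $t\in Y^+$ and $t>f+2D$, then $(t-2D,t)\setminus Y$ has measure at least $D$. So \eqref{eq1d} holds if half of $Y^+$ lies above $f+2D$. By symmetry, it holds if half of $Y^-$ lies below $f-2D$. In the remaining case, the pairs in $Y^+\times Y^-$ with $t-t'\leq4D$ have measure at least $D^2/4$, and \eqref{eq1d} follows again.

Let $x=(x',t)$ and $y=(x',t')$, with $t,t'$ as in \eqref{eq1d}. For every $z\in B\big(\frac{x+y}2,\frac{t-t'}4\big)$, one of the pairs $(x,z)$, $(z,y)$ is in $\cI$. Averaging in $z$,
\[
\frac1{(t-t')^{1+s}}\lesssim\int_{|x-z|\approx|z-y|\approx t-t'}\frac{\one_\cI(x,z)+\one_\cI(z,y)}{(t-t')^{d+1+s}}\,dz .
\]
Integrating the first term in $t'$ and the second in $t$ produces the kernels $|x-z|^{-d-s}$ and $|z-y|^{-d-s}$. After integrating in the other variables, we get $\int_{B'_1}D\lesssim\cE(1)$.
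\end{proof}

\section{Proof of the Main Lemma}\label{secfinal}

\subsection{The linearization}
The first variation is the sum of a term which is linear in $w$ and a term carried by the inverted pairs. Below, $\cL$ acts in the variable $x'$.

\begin{lemma}\label{lemsplit}
For $X\in C_c^\infty(B_6;\R^d)$,
\[
\Big|\int w\,\cL X_d\,dx+\iint_\cI k_X\Big|\lesssim(\Lambda+h^2)\|\nabla X\|_\infty+h\,\|X_d(\cdot,0)\|_{L^1(\R^n)} .
\]
\end{lemma}

\begin{proof}
We first prove the identity
\begin{equation}\label{eqexact}
\delta P_{\wt E}(X)=2\int w\,\cL X_d\,dx+2\iint_\cI k_X .
\end{equation}
By dominated convergence, it suffices to do so with $K$ replaced by $\min(K,M)$, $M>0$, in both $k_X$ and $\cL$. Then all the integrals converge absolutely.

Let $\varsigma(x,y)=\operatorname{sign}(y_d-x_d)$. The function $\varsigma k_X$ is antisymmetric, so its integral over $\wt E\times\wt E$ vanishes. Thus
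\[
\delta P_{\wt E}(X)-2\iint_\cI k_X=\int_{\wt E}\int_{\wt E^c}\varsigma k_X=\int_{\wt E}\int_{\R^d}\varsigma k_X\,dy\,dx .
\]
Write
\[
k_X(x,y)=\dv X(x)\,K(x-y)+\dv_y\big((X(y)-X(x))K(x-y)\big).
\]
The first term contributes nothing to the inner integral, because $K$ is even. By the divergence theorem on the two sides of $\{y_d=x_d\}$, the second contributes $2\cL X_d(x)$. As $\cL X_d$ has zero integral on each horizontal hyperplane, we can replace $\one_{\wt E}$ by $w$. This proves \eqref{eqexact}.

Now let $G(x)=\int_{B_{10}^c}(\one_E-\one_H)(y)K(x-y)\,dy$, so that $|G|+|\nabla G|\lesssim h$ in $B_6$. For $y\notin B_{10}$ we have $k_X(x,y)=\dv_x(X(x)K(x-y))$. Therefore
\begin{align*}
\delta P_E(X)-\delta P_{\wt E}(X)&=\int(1-2\cdot\one_E)\dv(GX)\\
&=-2\int_{\partial H}GX_d\,d\HH^n-2\int w\dv(GX).
\end{align*}
This is $O\big(h\|X_d(\cdot,0)\|_1+h^2\|\nabla X\|_\infty\big)$. The lemma follows from \eqref{eqalmost}.
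\end{proof}

In Lemma \ref{lemexc} we will show that the excess is of higher order:
\begin{equation}\label{eqexc}
\cE(3)\lesssim h^{1+\gamma}+\Lambda=:\theta .
\end{equation}
Let us see that this implies the Main Lemma. Fix $\chi\in C^\infty_c((-1,1))$ with $\chi=1$ on $[-1/2,1/2]$. Given $\phi\in C_c^\infty(B_3')$, we apply Lemma \ref{lemsplit} to $X=\phi(x')\chi(x_d)\,e_d$. Since $|\iint_\cI k_X|\lesssim\cE(3)\|\nabla\phi\|_\infty$, we get
\[
\Big|\int f\,\cL\phi\Big|\lesssim\theta\,\|\nabla\phi\|_\infty+h\,\|\phi\|_1 .
\]
Let $l$ be the affine function given by Lemma \ref{lemLP}, and put $H'=\{x_d<l(x')\}$. By Lemma \ref{lemgraph},
\[
|(E\triangle H')\cap B_\tau|\lesssim\cE(1)+\int_{B'_\tau}|f-l|\lesssim\theta+h\,\tau^{d+s},
\]
which is the desired estimate.

\subsection{Estimating the excess}
Let $a$ be given by \eqref{eqa} for $e=e_d$, so that $a_d=1$. Consider the even kernel
\[
J(z)=\cK(z):(a\otimes e_d)-(1-s)K(z)=(1+s)K(z)+z_d\,a\cdot\nabla K(z).
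\]
By Lemma \ref{lemstress},
\begin{equation}\label{eqJpos}
\iint|v(x)-v(y)|^2J\geq0\quad\text{for all }v\in H^{s/2}(\R^d).
\end{equation}
By homogeneity $\int K(z',t)\,dz'=c\,|t|^{-1-s}$, and horizontal derivatives of $K$ integrate to zero. Hence
\begin{equation}\label{eqJzero}
\int_{\R^n}J(z',t)\,dz'=0\quad\text{for a.e.\ }t .
\end{equation}
It is here that the exact constant $1-s$ in \eqref{eqa} is needed. We abbreviate $\phi_x=\phi(x')$.

\begin{lemma}\label{lemJ}
Let $\phi\in C_c^\infty(B'_5)$ with $0\leq\phi\leq1$ and $|\nabla\phi|\lesssim1$. Then $\iint_\cI\phi_x\phi_y\,J\geq-Ch\,\omega^{1-s}$.
\end{lemma}

\begin{proof}
Let $W(x,y)=|w(x)|$ if $y_d$ lies between $0$ and $x_d$, and $W(x,y)=0$ otherwise. Checking the cases $x_d>y_d>0$, $x_d>0>y_d$, and $0>x_d>y_d$, and using symmetry, we see that a.e.
\[
-w(x)w(y)=\one_\cI(x,y)+\one_\cI(y,x)-W(x,y)-W(y,x).
\]
By \eqref{eqslab}, the function $v=\phi w$ equals $\phi(x')\chi(x_d)(\one_E-\one_H)$. So it belongs to $H^{s/2}$.

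The kernel $J_\epsilon=J\,\one_{\{|z_d|>\epsilon\}}$ is integrable, and its integral is zero by \eqref{eqJzero}. Thus
\[
\frac12\iint|v(x)-v(y)|^2J_\epsilon=-\iint v(x)v(y)J_\epsilon=2\iint_\cI\phi_x\phi_yJ_\epsilon-2\iint\phi_x\phi_y\,W(x,y)J_\epsilon .
\]
Since $W(x,y)$ does not depend on $y'$, \eqref{eqJzero} allows us to replace $\phi_y$ by $\phi_y-\phi_x$ in the last integral. By \eqref{eqbasic}, that integral is $O(h\,\omega^{1-s})$ uniformly in $\epsilon$. Now let $\epsilon\to0$ and use \eqref{eqJpos}.
\end{proof}

\begin{lemma}\label{lemexc}
The estimate \eqref{eqexc} holds.
\end{lemma}

\begin{proof}
Let $3\leq R<R'\leq5$ with $R'-R=1/d$. Take $\phi\in C_c^\infty(B'_{R'})$ with $\one_{B'_R}\leq\phi\leq1$ and $\|\phi\|_{C^2}\lesssim1$, and set
\[
X(x)=\phi(x')^2\,\chi(x_d)\,x_d\,a .
\]
Then $X_d(\cdot,0)=0$ and $|\int w\,\cL X_d|\lesssim h\omega$. By Lemma \ref{lemsplit},
\begin{equation}\label{eqkX}
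\Big|\iint_\cI k_X\Big|\lesssim\Lambda+h\omega .
\end{equation}
If $|x_d|,|y_d|\leq\omega$, then $\dv X(x)=\phi_x^2+O(\omega)$ and
\[
X(x)-X(y)=\phi_x\phi_y(x_d-y_d)\,a+(\phi_x-\phi_y)(\phi_xx_d+\phi_yy_d)\,a .
\]
It follows that, on $\cI$,
\[
\big|k_X-\phi_x\phi_y\big((1-s)K+J\big)\big|\lesssim\big(\omega+|x-y|\big)K .
\]
The left-hand side vanishes unless $\min(|x'|,|y'|)<R'$. From \eqref{eqkX}, \eqref{eqbasic}, and Lemma \ref{lemJ} we deduce that
\[
\iint_\cI\phi_x\phi_yK\lesssim\Lambda+h\,\omega^{1-s}+\omega\,\cE(R').
\]
If $\min(|x'|,|y'|)<R$, then $1-\phi_x\phi_y\lesssim|x-y|$. So, by \eqref{eqbasic} once more,
\[
\cE(R)\lesssim\Lambda+h\,\omega^{1-s}+\omega\,\cE(R').
\]
We apply this inequality $2d$ times. Since $\cE(5)\lesssim1$ and $\omega\approx h^{1/d}$,
\[
\cE(3)\lesssim\Lambda+h\,\omega^{1-s}+\omega^{2d}\lesssim\Lambda+h^{1+\gamma}.\qedhere
\]
\end{proof}

\end{document}
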